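\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Ptop}{P_{\rm top}}
\newcommand{\ii}{\mathbf i}

\title[Exactly one rich phase transition]{Exactly one rich phase transition\\ for typical nonhyperbolic diffeomorphisms\\ with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the phase transitions of the central geometric potential for typical robustly transitive partially hyperbolic diffeomorphisms with one-dimensional center. In a $C^1$-open and dense set of such maps, every $C^{1+\alpha}$ diffeomorphism either is Anosov or has exactly one phase transition. This transition is of first order and rich: two fully supported Bernoulli equilibrium states coexist, and their central exponents have opposite signs. At all other parameters the pressure is real analytic and the equilibrium state is unique and exponentially mixing.

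The main step is to show that the entropy of nonhyperbolic ergodic measures stays a definite amount below the minimum of the pressure function. We obtain this from a random perturbation of high frequency, whose effect on the pressure we compute to second order.
\end{abstract}

\maketitle

\section{Introduction}

Pressure compares the invariant measures of a dynamical system by weighing their entropy against the average of an observable. For a diffeomorphism $f$ of a closed connected manifold $M$ and a continuous function $\psi$, it is given by
\[
 \Ptop(f,\psi)=\sup_\mu\Big(h(\mu)+\int\psi\,d\mu\Big),
\]
where $\mu$ runs over the invariant probability measures. The measures attaining the supremum are the \emph{equilibrium states} of $\psi$. If $f$ is a transitive Anosov diffeomorphism and $\psi$ is H\"older continuous, then $t\mapsto\Ptop(f,t\psi)$ is real analytic~\cite{Ru}. In general, a parameter at which analyticity fails is a \emph{phase transition}. It is of \emph{first order} if differentiability fails, and it is \emph{rich} if at least two equilibrium states with positive entropy coexist there.

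Let $\PH$ be the set of $C^1$ diffeomorphisms with a partially hyperbolic splitting $TM=E^s\oplus E^c\oplus E^u$ into nontrivial bundles with $\dim E^c=1$. For $f\in\PH$ put
\[
 \lambda=\lambda_f=\log\lVert Df|_{E^c}\rVert,\qquad \chi(\mu)=\int\lambda\,d\mu .
\]
An ergodic measure is \emph{hyperbolic} if its central exponent $\chi(\mu)$ is nonzero. We study the \emph{central geometric potential} $\varphi=-\lambda$ and its pressure function
\[
 P_f(t)=\Ptop(f,t\varphi)=\sup_\mu\big(h(\mu)-t\chi(\mu)\big).
\]

After earlier examples with one transition~\cite{LOR}, D\'iaz, Gelfert, and Rams~\cite{DGR14} constructed, for every $k$, a transitive partially hyperbolic set on which this function has $k$ rich phase transitions. They contrasted their examples with rational maps, which have at most two transitions~\cite{PRL}. They also pointed out that their construction is not generic, since it depends on particular heterodimensional cycles. This leaves open how many transitions a typical nonhyperbolic system has, and whether it has any. We answer this for robustly transitive diffeomorphisms. Let $\mathcal R$ be the $C^1$-interior of the set of transitive maps in $\PH$.

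\begin{maintheorem}\label{t1}
There is a $C^1$-open and dense subset $\mathcal O$ of $\mathcal R$ such that every $C^{1+\alpha}$ diffeomorphism $f\in\mathcal O$, $\alpha>0$, either is Anosov or has exactly one phase transition. In the second case $P_f$ has a unique minimum point $t_*$, and the following hold.
\begin{enumerate}
\item $P_f$ is real analytic on $\bR\setminus\{t_*\}$ and is not differentiable at $t_*$.
\item For $t\ne t_*$ the potential $t\varphi$ has a unique equilibrium state. It is Bernoulli, has full support, and has exponential decay of correlations for H\"older observables. Its central exponent is positive for $t<t_*$ and negative for $t>t_*$.
\item The potential $t_*\varphi$ has exactly two ergodic equilibrium states. Both are Bernoulli, with full support and positive entropy, and their central exponents have opposite signs.
\item There is $c>0$ such that every ergodic measure $\nu$ with $\lvert\chi(\nu)\rvert\le c$ satisfies $h(\nu)\le P_f(t_*)-c$.
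\end{enumerate}
\end{maintheorem}

Thus, among the smooth maps in $\mathcal O$, analyticity of $P_f$ is equivalent to uniform hyperbolicity. The density is in the $C^1$ topology, and we make no claim about $C^r$-density for $r>1$.

We work in the class $\BM\subset\PH$ of D\'iaz, Gelfert, and Zhang~\cite{DGZ}. It consists of the maps whose two strong foliations are minimal and which have, for some iterates, a stable and an unstable blender-horseshoe. This class is open and invariant under inversion. By a recent theorem of Crovisier and Potrie~\cite{CPot}, its union with the Anosov maps is dense in $\mathcal R$. Inside $\BM$ the bound known for rational maps holds without any genericity assumption.

\begin{maintheorem}\label{t2}
Let $f\in\BM$ be $C^{1+\alpha}$, and let $[t_-,t_+]$ be the interval on which $P_f$ attains its minimum. Outside this interval $P_f$ is real analytic, and the equilibrium state is unique, Bernoulli, fully supported, and exponentially mixing. Its central exponent is positive for $t<t_-$ and negative for $t>t_+$. In particular, there are at most two phase transitions.
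\end{maintheorem}

Theorem~\ref{t2} is an application of the theory of strong positive recurrence of Buzzi, Crovisier, and Sarig~\cite{BCS2}. It says nothing about the minimum, where nonhyperbolic measures compete with hyperbolic ones. A priori $P_f$ could be constant on an interval, or pass smoothly through its minimum. Our main work is to exclude both possibilities, by proving item (4) of Theorem~\ref{t1}.

Two families were understood before. For typical circle extensions of Anosov maps~\cite{HHTU,TY}, and for typical perturbations of time-one maps of Anosov flows~\cite{BFT,CPol}, there are two measures of maximal entropy with exponents of opposite signs. The transition is then at $t_*=0$, and Theorem~\ref{t1} can be assembled from those results and Theorem~\ref{t2}. The proofs use the invariance principle~\cite{Le,AV} and the special geometry of the center foliation.

The situation is different for Ma\~n\'e's derived from Anosov maps~\cite{Ma78}. Their measure of maximal entropy is unique~\cite{BFSV,Ur}, so $t_*\ne0$ and $P_f(t_*)<h_{\rm top}(f)$. Information on measures of nearly maximal entropy then does not reach the transition. Uniqueness of equilibrium states for these maps was proved in~\cite{CFT} under a condition on the size of the potential. The entropy spectrum of the central exponent was studied in~\cite{DGR19,DGZ}, where several shapes near the exponent zero were left possible. Item (4) implies that this spectrum is typically not concave (Corollary~\ref{c:spectrum}). Results that produce transitions by choosing the potential freely, such as~\cite{KQ,ABR}, are of another kind, because $\varphi$ is determined by the map.

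This dependence on the map is also the main difficulty. A perturbation changes the potential, and the resulting change of the pressure is of the same order as the gap we want to create. We therefore compute both. We compose $f$ with a random diffeomorphism that oscillates at a very small scale along $E^c$. It multiplies the central derivative by a factor of mean about one and small variance $\beta$. Put $\Lambda(\sigma)=\sigma(\sigma-1)\beta/2$. Roughly speaking, the best value of $h+\sigma\chi$ changes by $\Lambda(\sigma)$ for measures with negative exponent, and by $\Lambda(\sigma+1)$ for measures with positive exponent. A mixture of the two types gains an average of these numbers. A nonhyperbolic ergodic measure gains at most the minimum of $\Lambda$ on $[\sigma,\sigma+1]$, which is less.

Changing an exponent at second order by a local perturbation goes back to~\cite{SW,BB}, where the measure is the volume. Random perturbations that control many orbits at once appear in Tsujii's work~\cite{Ts}. The comparison of a random sum with its mean through high moments is standard in the theory of disordered systems.

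In Section~\ref{s:phases} we collect the results that we quote and prove Theorem~\ref{t2}. In Section~\ref{s:random} we construct the perturbation and prove an upper and a lower estimate for its effect. Section~\ref{s:proof} combines them and proves Theorem~\ref{t1}.

\section{Hyperbolic phases}\label{s:phases}

\subsection{Known facts}

We write $S_j\psi$ for Birkhoff sums. A \emph{horseshoe} is a hyperbolic set that is a disjoint union $K=K_0\cup\dots\cup f^{T-1}(K_0)$ of compact sets, with $f^T|_{K_0}$ conjugate to the full shift on $J\ge2$ symbols. Its entropy is $h(K)=(\log J)/T$. Its \emph{exponents} are the numbers $\chi(\mu)$ for the invariant measures $\mu$ on $K$. Horseshoes persist under $C^1$-small perturbations, with the same entropy and nearby exponents.

\smallskip
\noindent\textbf{(F1)} Every $f\in\PH$ is entropy expansive~\cite{CY,DF}. Hence entropy is upper semicontinuous, and the equilibrium states of a continuous potential form a nonempty compact set, which contains their ergodic components. The one-sided derivatives of $P_f$ at $t$ are the extreme values of $-\chi$ on the equilibrium states of $t\varphi$, see~\cite[Chapter 9]{Wa}. Moreover, by~\cite[Proposition 2.2]{Bo}, if $r$ is small, $\varepsilon>0$, and $\ell$ is large, then any $(\ell,r)$-separated subset of any Bowen ball $B_\ell(x,10r)$ has at most $e^{\varepsilon\ell}$ points.

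\smallskip
\noindent\textbf{(F2)} Let $f\in\PH$, let $\mu$ be ergodic with $h(\mu)>0$ and $\chi(\mu)\neq0$, and let $\varepsilon>0$. Then there is a horseshoe with entropy larger than $h(\mu)-\varepsilon$ whose exponents have the sign of $\chi(\mu)$ and are $\varepsilon$-close to it~\cite{Ka,Ge}. (These papers give basic sets. One extracts a horseshoe in the above sense by taking loops of a fixed large length that begin with a marker word.) If $f\in\BM$, the same holds when $\chi(\mu)=0$, with either sign for the exponents. See~\cite[Section 2.2]{DGZ}, which builds on~\cite{DGS,YZ}. Every $f\in\BM$ has horseshoes of both signs.

\smallskip
\noindent\textbf{(F3)} Let $f$ be $C^{1+\alpha}$, let $\psi$ be H\"older, and let $O$ be a hyperbolic periodic orbit. At most one ergodic hyperbolic equilibrium state of $\psi$ is homoclinically related to $O$. If it exists, its support is the homoclinic class of $O$, and it is the product of a Bernoulli scheme with a cycle whose length is the period of the class~\cite[Section 1.6]{BCS1}.

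\smallskip
\noindent\textbf{(F4)} A \emph{$(\chi_0,\varepsilon)$-Pesin block} is a set whose orbit carries a splitting $E^-\oplus E^+$ such that, for some constant $K$, all $y$ in the set, all $n\in\mathbb Z$, and all $j\ge0$,
\[
 \max\big\{\lVert Df^j|_{E^-(f^ny)}\rVert,\lVert Df^{-j}|_{E^+(f^ny)}\rVert\big\}\le Ke^{-\chi_0j+\varepsilon|n|}.
\]
Let $f$ be $C^{1+\alpha}$, let $X$ be a Borel homoclinic class, and let $\psi$ be H\"older. Suppose that there is $\chi_0>0$ such that, for each $\varepsilon>0$, some $(\chi_0,\varepsilon)$-Pesin block has measure bounded away from zero for all ergodic $\nu$ on $X$ with $h(\nu)+\int\psi\,d\nu$ close enough to the pressure of $\psi$ on $X$. Then $\psi$ has a unique equilibrium state on $X$. It is exponentially mixing if $X$ has period one. For every H\"older $\psi'$, the pressure of $\psi+s\psi'$ on $X$ is real analytic in $s$ near $0$. See~\cite[Section 1.6]{BCS2}.

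\subsection{Equilibrium states with nonzero exponent}

If $f\in\PH$ is $C^{1+\alpha}$, then $E^c$ and $\lambda$ are H\"older continuous.

\begin{lemma}\label{l:phases}
Let $f\in\BM$ be $C^{1+\alpha}$ and let $t\in\bR$. For each sign, $t\varphi$ has at most one ergodic equilibrium state whose exponent has that sign. Such a state is Bernoulli, with full support and positive entropy. Moreover,
\begin{equation}\label{e:notfrozen}
 P_f(t)>\max_\mu\int t\varphi\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
For an ergodic measure with $\chi>0$, the Pesin stable manifolds are strong stable leaves, and the unstable ones are tangent to $E^c\oplus E^u$. By minimality, each strong stable leaf crosses each disk tangent to $E^c\oplus E^u$. So all such measures are homoclinically related. For the same reason, if $p$ is a periodic point with positive exponent, then $W^u(p)$ meets $W^s(f(p))$ transversally, and the class has period one~\cite{AC}. The class is all of $M$, since $W^u(p)$ is dense and $W^s(p)$ crosses each of its open subsets. The same holds for $\chi<0$. Now (F3) gives the first two assertions.

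For $t=0$, inequality~\eqref{e:notfrozen} says that the entropy is positive. For $t\ne0$, an ergodic measure maximizing $\int t\varphi\,d\mu$ is hyperbolic, because both signs occur. If~\eqref{e:notfrozen} failed, it would be an equilibrium state of zero entropy.
\end{proof}

\subsection{Proof of Theorem~\ref{t2}}

Both signs occur, so $P_f(t)\to\infty$ as $|t|\to\infty$. After passing to $f^{-1}$ if necessary, it is enough to consider $t<t_-$. By (F1) there is $c>0$ such that all equilibrium states of $t\varphi$ have $\chi\ge2c$. The ergodic measures with $\chi>0$ are carried by one Borel homoclinic class $X$, of period one. On $(-\infty,t_-)$ the function $P_f$ therefore equals the pressure on $X$. By Lemma~\ref{l:phases}, it only remains to check the hypothesis of (F4).

Given $\varepsilon>0$, let $\varepsilon'=\min\{\varepsilon/2,c/4\}$ and $b_k=\max\{0,c-S_k\lambda/k\}$. For every equilibrium state $\mu$ we have $\int b_k\,d\mu\to0$. The convergence is monotone along powers of $2$, so it is uniform by Dini's theorem. By upper semicontinuity of entropy, we can choose $k$ so that $\int b_k\,d\nu$ is as small as we like for all $\nu$ with $h(\nu)-t\chi(\nu)$ close enough to $P_f(t)$. By the maximal ergodic inequality, these measures give mass at least $1/2$ to the set of points $y$ such that
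\[
 \sum_{|i|\le j}b_k(f^iy)\le\varepsilon'(2j+1)\quad\text{for all }j\ge0 .
\]
There is a constant $C_k$ with $S_j\lambda\ge cj-S_jb_k-C_k$ for all $j$. So for such $y$, all $n\in\mathbb Z$, and all $j\ge0$,
\[
 S_j\lambda(f^{n-j}y)\ge cj/2-\varepsilon|n|-\varepsilon'-C_k .
\]
By domination, this set is a $(\chi_0,\varepsilon)$-Pesin block for $E^-=E^s$ and $E^+=E^c\oplus E^u$, with $\chi_0$ independent of $\varepsilon$. \qed

\section{Random perturbations}\label{s:random}

In this section $f\in\PH$ is fixed. We construct random maps $g_\omega$ near $f$. The main results are Propositions~\ref{p:upper} and~\ref{p:lower}.

Changing the metric changes $\lambda$ by a coboundary. By~\cite{Go} we may thus assume that the three bundles are almost orthogonal and that, for some $\kappa>0$ and all $x$,
\begin{equation}\label{e:adapted}
\begin{split}
 \lVert Df|_{E^s(x)}\rVert&\le e^{-5\kappa}\min\{1,e^{\lambda(x)}\},\\
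 \lVert (Df|_{E^u(x)})^{-1}\rVert^{-1}&\ge e^{5\kappa}\max\{1,e^{\lambda(x)}\}.
\end{split}
\end{equation}
For a tangent vector let $|v|=\max\{\lVert v^s\rVert,\lVert v^c\rVert,\lVert v^u\rVert\}$ and $v^{cs}=v^s+v^c$. Let $\pi^c$ be the projection to $E^c$. Tangent spaces at nearby points are identified by parallel transport.

There are two parameters: first a small amplitude $\delta$ is chosen, and then a large frequency $N$. The letter $C$ and the symbol $O(\cdot)$ stand for constants that depend only on $f$ and on the data $\psi,\sigma$ below. The threshold for $\delta$ depends only on these as well. Terms $o(1)$ tend to zero as $N\to\infty$, uniformly in the point and in $\omega$.

\subsection{Construction of the perturbation}

Let $\rho=N^{-1/2}$ and let $Z$ be a maximal $\rho$-separated subset of $M$. Choose smooth functions $b_z$, $z\in Z$, supported in $B(z,2\rho)$, with
\[
 \sum_z b_z^2=1,\qquad \lVert Db_z\rVert\le C/\rho .
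\]
The supports have bounded multiplicity. In the exponential chart at $z$, let $e_z$ be a constant vector field equal to a unit vector of $E^c(z)$. Let $\theta_z$ be the linear function that vanishes on $E^s(z)\oplus E^u(z)$ and has $\theta_z(e_z)=1$.

Let $\omega=(\omega_z)_{z\in Z}$ be independent random variables, uniformly distributed on $\{0,\pm1,\pm\ii\}\subset\mathbb C$. Put $\zeta_z=\omega_ze^{\ii N\theta_z}$ and
\[
 V_\omega=\frac\delta N\sum_zb_z\,(\operatorname{Im}\zeta_z)\,e_z,\qquad
 A_\omega=\delta\sum_zb_z\operatorname{Re}\zeta_z .
\]
Let $H^s_\omega$ be the flow of $V_\omega$, let $H_\omega=H^1_\omega$, and define
\[
 g_\omega=f\circ H_\omega,\qquad a_\omega(x)=\int_0^1A_\omega(H^s_\omega x)\,ds .
\]
Finally, set
\[
 I(x)=\{z\in Z\colon d(z,x)\le4\rho\},\qquad \beta=\tfrac25\delta^2,\qquad \Lambda(\sigma)=\tfrac12\sigma(\sigma-1)\beta .
\]

\begin{lemma}\label{l:random}
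For large $N$ the following hold.
\begin{enumerate}
\item[(R1)] $d(H_\omega x,x)\le C/N$. On $B(x,\rho)$, both $H_\omega$ and $a_\omega$ depend only on the $\omega_z$ with $z\in I(x)$.
\item[(R2)] $|a_\omega|\le C\delta$ and $DH_\omega=\mathrm{Id}+(e^{a_\omega}-1)\pi^c+o(1)$.
\item[(R3)] If $y=\exp_xv\in B(x,\rho)$, then $|a_\omega(x)-a_\omega(y)|\le CN(|v^c|+o(1)|v|)$.
\item[(R4)] For every point $x$, the random variable $a=a_\omega(x)$ satisfies
\[
 \log\bE\, e^{\sigma a}=\Lambda(\sigma)+O(\delta^3),\qquad
 \frac{\bE\, ae^{\sigma a}}{\bE\, e^{\sigma a}}=\Lambda'(\sigma)+O(\delta^3).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Property (R1) is immediate. We have $1/(N\rho)=o(1)$, and $\theta_z\otimes e_z=\pi^c+o(1)$ on the support of $b_z$. Hence $DV_\omega=A_\omega\pi^c+o(1)$, and the variational equation gives (R2). In the same way $|DA_\omega\, v|\le CN(|v^c|+o(1)|v|)$. Composing with $DH^s_\omega$ and integrating gives (R3).

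For (R4), fix a unit vector $e\in E^c(x)$ and let $A'=\delta\sum_z\pm b_z\operatorname{Im}\zeta_z$ at $x$, where the signs are those for which $e_z=\pm e+o(1)$. Then $NV_\omega(x)=A'e+o(1)$. The derivative of $A_\omega$ along $V_\omega$ at $x$ is $-(A')^2+o(1)$, and its second derivative along the flow is $O(\delta^3)$. Therefore
\[
 a=A_\omega(x)-\tfrac12(A')^2+O(\delta^3).
\]
The $\zeta_z$ are independent, with $\bE\zeta_z=\bE\zeta_z^2=0$ and $\bE|\zeta_z|^2=4/5$. So $\bE A_\omega=0$ and $\bE A_\omega^2=\bE(A')^2=\beta$. It follows that $\bE a=-\beta/2+O(\delta^3)$ and $\bE a^2=\beta+O(\delta^3)$. Now expand the exponential.
\end{proof}

By (R2), the map $g_\omega$ is $C\delta$-close to $f$ in the $C^1$ topology. Its derivative is $o(1)$-close to a bundle map that preserves the splitting of $f$ and is uniformly dominated. By the cone criterion, the bundles of $g_\omega$ are $o(1)$-close to those of $f$, and so
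\begin{equation}\label{e:newlambda}
 \lambda_{g_\omega}=\lambda+a_\omega+o(1).
\end{equation}
The construction is symmetric in time. Indeed, $H_\omega^{-1}=H_{-\omega}$, and
\begin{equation}\label{e:reverse}
 H_\omega\circ g_\omega^{-1}\circ H_\omega^{-1}=f^{-1}\circ H_{-\omega},\qquad a_{-\omega}\circ H_\omega=-a_\omega .
\end{equation}
Thus $g_\omega^{-1}$ is smoothly conjugate to the random perturbation of $f^{-1}$ built from $-\omega$, which has the same law as $\omega$.

We can now state the two estimates. Let $n_0=(\log N)^4$.

\begin{proposition}\label{p:upper}
Let $\sigma\in\bR$, and let $\psi$ be continuous with $\Ptop(f,\psi)>\max_\mu\int\psi\,d\mu$. Let $\delta$ be small and $N$ large. With probability at least $1-e^{-3n_0}$, the map $g_\omega$ has a $C^1$-neighborhood in which every ergodic measure $\nu$ of every map satisfies
\[
 h(\nu)-(\dim M)\max\{\chi(\nu),0\}+\int(\psi+\sigma a_\omega)\,d\nu\le\Ptop(f,\psi)+\Lambda(\sigma)+C\delta^3 .
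\]
\end{proposition}

\begin{proposition}\label{p:lower}
Let $\sigma\in\bR$ and let $\delta$ be small. Let $K$ be a horseshoe of $f$ whose exponents are negative and $\delta^3$-close to a number $\chi_0$ with $\chi_0+\Lambda'(\sigma)\le-\beta/4$. For large $N$ there is an event of probability at least $e^{-n_0}$ on which $g_\omega$ has an ergodic measure $\nu$ with
\[
 h(\nu)\ge h(K)-\tfrac12\sigma^2\beta-C\delta^3,\qquad |\chi(\nu)-\chi_0-\Lambda'(\sigma)|\le C\delta^3 .
\]
This event depends only on the $\omega_z$ with $d(z,K)\le5\rho$. The constant $C$ does not depend on $K$.
\end{proposition}

\subsection{Pairs of nearby orbits}

Let $x,y$ be nearby points and $v=\exp_x^{-1}y$. We call the pair \emph{$\vartheta$-unstable} if $|v^{cs}|\le\vartheta|v^u|$, and \emph{unstable} if this holds with $\vartheta=1$.

\begin{lemma}\label{l:pairs}
For every small $\eta>0$ there is $r>0$ such that the following holds for large $N$. Let $g$ be $g_\omega$, or a map sufficiently $C^1$-close to it. Let $d(x,y)\le10r$, let $v'=\exp_{gx}^{-1}gy$, and let $\vartheta\in\{\eta,1\}$.
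\begin{enumerate}
\item[(a)] If $(x,y)$ is $\vartheta$-unstable, then $(gx,gy)$ is $e^{-2\kappa}\vartheta$-unstable and
\[
 |v'|\ge e^{4\kappa}\max\{1,e^{\lambda(x)}\}\,|v| .
\]
\item[(b)] Otherwise $|v'^{cs}|\le\exp(\lambda(x)+\bar a+C\eta)\,|v^{cs}|$, where $\bar a$ is the maximum of $a_\omega$ on the geodesic segment from $x$ to $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrate $Dg$ along the segment and use (R2). If $r$ is small and $N$ is large, then $v'$ differs from $Df(x)(v^s+e^{a'}v^c+v^u)$ by at most $\eta^2|v|$. Here $a'$ is a value of $a_\omega$ on the segment, so $|a'|\le\kappa$. Both items follow from~\eqref{e:adapted}. In case (b) we use $|v|\le\eta^{-1}|v^{cs}|$.
\end{proof}

We will use the lemma in the following way. Suppose that two orbits stay $10r$-close during a time interval. If the pair is $\vartheta$-unstable at some time, then (a) applies at all later times. If it is not, then (b) applies at all earlier times.

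From now on $\eta\le\delta^4$, and $r$ is given by Lemma~\ref{l:pairs}.

\subsection{Revealing $\omega$ along an itinerary}

The position of an orbit with a prescribed itinerary depends on the variables $\omega_z$ that it will meet in the future. The next lemma shows that this dependence does not affect the values of $a_\omega$. Let $m_1=\lceil\kappa^{-1}\log N\rceil$.

Fix times $j_0\le j_1$ and points $w_j$ for $j_0\le j\le j_1+m_1$. Suppose that some coordinates of $\omega$ have already been revealed. For each $\omega$ compatible with them, let $Y(\omega)$ be a possibly empty set of $g_\omega$-orbits $y=(y_j)$ such that $d(y_j,w_j)\le2r$ at these times. Assume the following.
\begin{enumerate}
\item[$(*)$] If $y\in Y(\omega)$, $y'\in Y(\omega')$, $j_0\le j\le j_1$, and $g_\omega(y'_i)=y'_{i+1}$ for $j_0\le i<j$, then $(y_j,y'_j)$ is $\eta$-unstable or $d(y_j,y'_j)\le N^{-2}$.
\end{enumerate}

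\begin{lemma}\label{l:explore}
There is a constant $L$, depending only on $f$, for which the following procedure exists. For $j=j_0,\dots,j_1$ in turn, a point $x_j$ is chosen as a function of the coordinates revealed so far, and then the $\omega_z$ with $z\in I(x_j)$ are revealed. For every $\omega$ and every $y\in Y(\omega)$,
\[
 d(x_j,y_j)\le L/N\quad\text{and}\quad|a_\omega(x_j)-a_\omega(y_j)|\le\delta^3 .
\]
\end{lemma}

\begin{proof}
Suppose that the points before $x_j$ have been chosen. If $Y(\omega')$ is empty for all $\omega'$ compatible with the revealed coordinates, choose $x_j$ arbitrarily. Otherwise select a compatible $\omega'$ and some $y'\in Y(\omega')$, and put $x_j=y'_j$.

Let $\omega$ be compatible and let $y\in Y(\omega)$. By induction, $y'_i\in B(x_i,\rho)$ for $i<j$. On these balls $g_\omega=g_{\omega'}$ by (R1), so $(*)$ applies. If $d(y_j,y'_j)\le N^{-2}$, we are done by (R3).

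Suppose that the pair is $\eta$-unstable. From time $j$ on, $y'$ is a $C/N$-pseudo-orbit of $g_\omega$. Take $L$ large compared with this constant. If $d(y_j,y'_j)>L/N$, then Lemma~\ref{l:pairs}(a) shows inductively that the pair stays unstable and that $|v|$ grows by a factor of at least $e^{2\kappa}$ at each step. Within $m_1$ steps the distance exceeds $4r$. This is impossible, since both orbits are $2r$-close to $w$. Hence $d(y_j,y'_j)\le L/N$, and (R3) gives $|a_\omega(y_j)-a_\omega(y_j')|\le CL(\eta+o(1))\le\delta^3$.
\end{proof}

Call the step $j$ \emph{fresh} if no coordinate in $I(x_j)$ was revealed before it. At a fresh step, the conditional law of $a_\omega(x_j)$ given the past is the law described in (R4).

\subsection{Proof of Proposition~\ref{p:upper}}

Write $P=\Ptop(f,\psi)$. Take $\eta=\delta^4$. Take $r$ so small that (F1) applies and that $\psi$ and $\lambda$ vary by less than $\delta^3$ on balls of radius $10r$.

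\subsubsection{Words}
Let $\ell=\lfloor c_0\log N\rfloor$, where the constant $c_0>0$ is such that $f^q$ and $g_\omega^q$ are $N^{1/8}$-Lipschitz for $|q|\le\ell$. Let $E$ be a maximal $(\ell,r)$-separated set for $f$. By the hypothesis on $\psi$ there is $\gamma>0$, independent of $\delta$, such that for large $N$
\begin{equation}\label{e:letters}
 \sum_{e\in E}e^{S_\ell\psi(e)}\le e^{\ell(P+\delta^3)},\qquad S_\ell\psi\le\ell(P-\gamma),\qquad \#E\le e^{C\ell}.
\end{equation}

Divide time into \emph{windows} $[i\ell,(i+1)\ell)$. A \emph{word} assigns a \emph{letter} $e\in E$ to each of a number of consecutive windows. It defines a sequence of points $w_j$, equal to $e,f(e),\dots,f^{\ell-1}(e)$ on a window with letter $e$. An orbit \emph{follows} the word if $d(y_j,w_j)\le2r$ at all these times.

For each point of $M$ choose a letter whose $f$-orbit stays $r$-close to its own for $\ell$ steps. This assigns an \emph{itinerary} to every orbit of a map close to $g_\omega$. By (R1), the orbit stays $3r/2$-close to the points of its itinerary.

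Let $n$ and $m_2$ be the least multiples of $\ell$ above $n_0$ and $m_1+\ell$, respectively. Let $m=m_0n$, where the integer $m_0$, depending only on $f$, is chosen below.

\subsubsection{States}
For a word $w$ on $[-m-\ell,0)$ define
\[
 \varrho(w)=e^{-\kappa m}\min_{-m\le j\le0}\exp\Big(-\sum_{i=-m}^{j-1}\big(\lambda(w_i)+\kappa\big)\Big).
\]
Since $\varrho(w)\ge e^{-Cm}$, there is a set of at most $e^{Cm}$ points that is $\varrho(w)/2$-dense in $M$ for all $w$. A \emph{state} $s=(w,x)$ consists of such a word and a point of this set. There are at most $e^{Cn}$ states.

For a word $u$ on $[0,n+m_2)$, let $Y_s(u,\omega)$ be the set of $g_\omega$-orbits that follow $wu$ and satisfy $d(y_{-m},x)\le\varrho(w)$. These sets satisfy $(*)$ with $j_0=-m$ and $j_1=n-1$. Indeed, suppose that the pair in $(*)$ is not $\eta$-unstable at time $j$. Then Lemma~\ref{l:pairs}(b) applies at all earlier times, and the definition of $\varrho$ gives
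\[
 d(y_j,y'_j)\le C\eta^{-1}e^{-\kappa m+Cn}.
\]
This is less than $N^{-2}$ if $m_0$ is large enough.

Write $S_n\psi(u)=\sum_{j=0}^{n-1}\psi(u_j)$ and define
\[
 \mathcal Z_s(\omega)=\sum_ue^{S_n\psi(u)}\sup_{y\in Y_s(u,\omega)}\exp\Big(\sigma\sum_{j=0}^{n-1}a_\omega(y_j)\Big),
\]
where the supremum over the empty set is zero.

\subsubsection{Moments}
We claim that, for every fixed $k$ and all large $N$,
\begin{equation}\label{e:moment}
 \bE\,\mathcal Z_s^k\le\exp\big(kn(P+\Lambda(\sigma)+C\delta^3)\big),
\end{equation}
with $C$ independent of $k$.

Fix words $u^1,\dots,u^k$, and let $w^i_j$ be the points defined by $wu^i$. Call a window $[j_*,j_*+\ell)\subset[0,n)$ of $u^i$ \emph{repeated} if $d(w^i_{j_*+q},c_q)\le5r$ for all $0\le q<\ell$, for some sequence $(c_q)$ of one of the two forms
\begin{align*}
 c_q&=w^{i'}_{j'+q}&&\text{with } i'<i,\ -m-\ell\le j'\le n,\\
 c_q&=w^i_{j_*-p+(q\bmod p)}&&\text{with } 1\le p\le j_*+m+\ell .
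\end{align*}
This notion does not involve $\omega$. Order the windows first by $i$ and then by time. The at most $Ckn$ sequences above are determined by the earlier letters. By (F1), at most $Ckn\,e^{\delta^3\ell}$ letters make a given window repeated.

Apply Lemma~\ref{l:explore} to $u^1,\dots,u^k$ one after the other, keeping all revealed coordinates. Suppose that there are orbits $y^i\in Y_s(u^i,\omega)$ for all $i$. We show that every step $j\in[0,n)$ that is not fresh lies in a repeated window.

At such a step, $y^i_j$ is $9\rho$-close to $y^{i'}_{j''}$ for an earlier step $(i',j'')$. Hence $d(y^i_{j+q},y^{i'}_{j''+q})\le N^{-1/4}$ for $|q|\le\ell$. If $i'<i$, the window of $j$ is repeated with a sequence of the first form. If $i'=i$, put $p=j-j''$. Then $y^i_{j_*+q}$ is $\ell N^{-1/4}$-close to $y^i_{j_*-p+(q\bmod p)}$ for $0\le q<\ell$, which gives the second form.

Consider the product of $\exp(\sigma a_\omega(x^i_j)-\Lambda(\sigma)-C\delta^3)$ over the fresh steps with $j\in[0,n)$. By (R4) and successive conditioning, its expectation is at most one. At the other steps we use $|a_\omega|\le C\delta$. If $R$ is the number of repeated windows, we obtain
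\[
 \bE\prod_{i=1}^k\sup_{y\in Y_s(u^i,\omega)}\exp\Big(\sigma\sum_{j=0}^{n-1}a_\omega(y_j)\Big)\le\exp\big(kn(\Lambda(\sigma)+C\delta^3)+C\delta\ell R\big).
\]

Multiply by $\prod_ie^{S_n\psi(u^i)}$ and sum over the letters, from the last window to the first. By~\eqref{e:letters}, a window in $[0,n)$ contributes at most
\[
 e^{\ell(P+\delta^3)}+Ckn\,e^{\delta^3\ell}\,e^{\ell(P-\gamma)}e^{C\delta\ell}\le e^{\ell(P+2\delta^3)} .
\]
Here we used that $\delta$ is small compared with $\gamma$ and that $\log n=o(\ell)$. The windows after time $n$ contribute at most $N^C\le e^{\delta^3n}$ for each word. This proves~\eqref{e:moment}.

Now take $k$ to be a large multiple of $\delta^{-3}$. Markov's inequality and a union bound over the states show that, with probability at least $1-e^{-3n_0}$,
\begin{equation}\label{e:allstates}
 \mathcal Z_s(\omega)\le\exp\big(n(P+\Lambda(\sigma)+C\delta^3)\big)\quad\text{for all states }s .
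\end{equation}

\subsubsection{Invariant measures}
Fix $\omega$ satisfying~\eqref{e:allstates}. Let $g$ be so close to $g_\omega$ that Lemma~\ref{l:pairs} applies, that $|\lambda_g-\lambda-a_\omega|\le\delta^3$, and that the two orbits of any point stay $N^{-2}$-close for $2(m+n)$ steps in both directions. Let $\nu$ be ergodic for $g$. Put $\Psi=\psi+\sigma a_\omega$ and $\bar\chi=\max\{\chi(\nu),0\}$. Birkhoff sums now refer to $g$.

We use Katok's entropy formula~\cite{Ka} and the ergodic theorem. They give $r'>0$ with the following property, for any fixed $T_0$ and all large multiples $T$ of $n$. There is a $(T-T_0,r')$-separated set of at least $e^{T(h(\nu)-\delta^3)}$ points on which
\[
 \Big|S_jF-j\int F\,d\nu\Big|\le\delta^3T\quad\text{for } j\le T,\ F\in\{\Psi,\lambda+a_\omega\}.
\]
Some ball of radius $e^{-T(\bar\chi+5\delta^3)}$ contains a subset $G$ of these points with
\begin{equation}\label{e:cardG}
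 \#G\ge\exp\big(T(h(\nu)-(\dim M)\bar\chi-C\delta^3)\big).
\end{equation}

Take two points of $G$ whose itineraries agree up to a time $j<T$. \emph{At time $j$ the pair is unstable or its distance is at most $e^{-\delta^3T}$.} Indeed, if it is not unstable, then Lemma~\ref{l:pairs}(b) applies at all earlier times. By induction the distances at those times are at most $e^{-\delta^3T}$, so the variation of $a_\omega$ between the two orbits is negligible for large $T$. The total growth is then at most $e^{T(\bar\chi+3\delta^3)}$.

This has two consequences. First, choose $T_0$ large in terms of $r'$. If two points of $G$ had the same itinerary on $[0,T)$, then by Lemma~\ref{l:pairs}(a) they would be $r'$-close up to time $T-T_0$. So distinct points of $G$ have distinct itineraries on $[0,T)$.

Second, consider the points of $G$ with a given itinerary on $[0,in)$, where $m+\ell\le in<T$. Shift time by $in$, and let $w$ be the part of this itinerary on $[-m-\ell,0)$. If two of these orbits form an unstable pair at time $-m$, then Lemma~\ref{l:pairs}(a) gives, for $-m\le j\le0$,
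\[
 d(y_{-m},y'_{-m})\exp\Big(\sum_{i'=-m}^{j-1}\big(\lambda(w_{i'})+3\kappa\big)\Big)e^{4\kappa|j|}\le C .
\]
Hence $d(y_{-m},y'_{-m})\le Ce^{-\kappa m}\varrho(w)\le\varrho(w)/2$. The bound $\varrho(w)/2$ also holds for the other pairs when $T$ is large. So there is a single state $s=(w,x)$ with $d(y_{-m},x)\le\varrho(w)$ for all these orbits. If such an orbit has itinerary $u$ on $[0,n+m_2)$, then the $g_\omega$-orbit through $y_{-m}$ belongs to $Y_s(u,\omega)$.

Let $W_i$ be the sum, over the itineraries on $[0,in)$, of the maximum of $e^{S_{in}\Psi}$ over the points of $G$ with that itinerary. The second consequence gives
\[
 W_{i+1}\le e^{2\delta^3n}\max_s\mathcal Z_s(\omega)\,W_i\quad\text{ whenever } m+\ell\le in<T.
\]
The initial terms $W_i$ are bounded independently of $T$. The first consequence gives $W_{T/n}\ge\#G\cdot\exp(T\int\Psi\,d\nu-\delta^3T)$. Combine these with~\eqref{e:allstates} and~\eqref{e:cardG}, and let $T\to\infty$. \qed

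\subsection{Proof of Proposition~\ref{p:lower}}

Let $T$ and $J$ be the period and the number of symbols of $K$. Let $q\in K_0$ be the periodic point coded by the constant sequence of $1$'s, and let $\chi_q<0$ be its exponent. Take $\eta\le\delta^4$ so small that the term $C\eta$ in Lemma~\ref{l:pairs}(b) is less than $|\chi_q|/2$. Constants with the subscript $K$ may depend on $K$ and $\delta$, but not on $N$.

Let $n$ and $n'$ be the least multiples of $T$ above $n_0$ and $n_0^{3/4}$. Choose an integer $m_K$ of order $C_K\log N$ such that two points of $K$ are $1/N$-close whenever their codes agree during $m_K$ time steps in both directions.

\subsubsection{Shadowing}
There is $L_K$ such that, for large $N$ and all $\omega$, every orbit in $K$ is $L_K/N$-shadowed by a $g_\omega$-orbit. This is the usual $C^0$-stability of hyperbolic sets, and we recall its proof.

In exponential charts along the orbit, write $g_\omega$ as $v\mapsto D_jv+R_j(v)$, where $D_j$ is the derivative of $f$. Use a norm adapted to $K$. On the ball of radius $L_K/N$ we have $\lVert R_j\rVert\le(C_K+o(1)L_K)/N$. Define a map on sequences by
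\[
 \widehat v^{\,cs}_{j+1}=D_jv_j^{cs}+R_j(v_j)^{cs},\qquad \widehat v^{\,u}_j=D_j^{-1}\big(v^u_{j+1}-R_j(v_j)^u\big).
\]
For large $L_K$ it sends the product of these balls into itself. The Schauder--Tychonoff theorem gives a fixed point, which is an orbit of $g_\omega$.

\subsubsection{Good words}
Let $\Omega_0$ be the event that $\omega_z=0$ for all $z\in I(f^jq)$ and all $j$. Its probability is at least some $c_K>0$. On $\Omega_0$ we have $g_\omega=f$ and $a_\omega=0$ on the $\rho$-neighborhood of the orbit of $q$. We regard these coordinates as revealed.

For $u\in\{1,\dots,J\}^{n/T}$, let $x^u\in K_0$ be the point whose code is $u$ during the time interval $[0,n)$ and is $1$ elsewhere. For $\omega\in\Omega_0$, let $Y(u,\omega)$ be the nonempty set of $g_\omega$-orbits that $L_K/N$-shadow the orbit of $x^u$. At time $-m_K$ all these orbits lie on the local unstable manifold of one point of the orbit of $q$. So they form $\eta$-unstable pairs at that time. By Lemma~\ref{l:pairs}(a), condition $(*)$ holds with $j_0=-m_K$ and $j_1=n-1$.

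Call $u$ \emph{sparse} if the points $f^j(x^u)$, $m_K\le j<n-m_K$, are at pairwise distances larger than $20\rho$. If two of them are closer, their times are congruent modulo $T$, and two different subwords of $u$ of length $\lfloor c_K\log N\rfloor$ coincide. So the proportion of words that are not sparse is at most $n^2J^{-\lfloor c_K\log N\rfloor}$, which tends to zero.

Apply Lemma~\ref{l:explore} to a sparse word. Suppose that a step $j\in[m_K,n-m_K)$ is not fresh. Then $f^j(x^u)$ is $9\rho$-close to a point of the orbit of $q$, or to a point $f^{j'}(x^u)$ with $|j'|\le m_K$. Each of these points accounts for at most one $j$. Hence all but $C_K\log N$ steps in $[0,n)$ are fresh.

Define a probability $\bQ$ on $\Omega_0$ as follows. At each fresh step $j\in[0,n)$, multiply the conditional law of the newly revealed coordinates by $e^{\sigma a_\omega(x_j)}$ and normalize. By (R4), under $\bQ$ the conditional mean of $a_\omega(x_j)$ at these steps is $\Lambda'(\sigma)+O(\delta^3)$. By Kolmogorov's maximal inequality for martingales, with $\bQ$-probability at least $1/2$ all partial sums of these variables are within $n^{3/5}$ of the sums of their conditional means. On this event,
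\begin{equation}\label{e:good}
 \Big|\sum_{i=0}^{j-1}a_\omega(y_i)-j\Lambda'(\sigma)\Big|\le C\delta^3j+n^{2/3}\quad\text{for all }j\le n,\ y\in Y(u,\omega).
\end{equation}
On the same event, the density of $\bQ$ with respect to $\bP(\,\cdot\mid\Omega_0)$ is at most
\[
 \exp\big(n(\sigma\Lambda'(\sigma)-\Lambda(\sigma)+C\delta^3)\big)=\exp\big(n(\tfrac12\sigma^2\beta+C\delta^3)\big).
\]

Call $u$ \emph{good} for $\omega$ if~\eqref{e:good} holds. We have shown that, given $\Omega_0$, each sparse word is good with probability at least
\[
 \pi=\tfrac12\exp\big(-n(\tfrac12\sigma^2\beta+C\delta^3)\big).
\]
The number of good words is at most $J^{n/T}$, and its conditional mean is at least $\pi J^{n/T}/2$. So it is at least $\pi J^{n/T}/4$ with conditional probability at least $\pi/4$. This is the required event. Its probability is at least $c_K\pi/4\ge e^{-n_0}$, and by (R1) it depends only on the stated coordinates.

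\subsubsection{Concatenation}
Fix $\omega$ in this event. Consider a bi-infinite concatenation of good words, each preceded by $n'/T$ symbols $1$. Let $y'$ be a $g_\omega$-orbit that $L_K/N$-shadows the corresponding orbit in $K$. Shift time so that one of the good words, $u$, occupies $[0,n)$, and take $y\in Y(u,\omega)$. The two orbits are $C_K/N$-close on $[-n'+m_K,n+n'-m_K]$. We claim that
\begin{equation}\label{e:sync}
 d(y_j,y'_j)\le N^{-2}\quad\text{for }0\le j\le n .
\end{equation}

We argue by induction on $j$. If the pair is unstable at time $j$, it expands until time $n+n'-m_K$, and~\eqref{e:sync} follows. Otherwise Lemma~\ref{l:pairs}(b) applies on $[-n'+m_K,j)$, which we split into three parts.
\begin{itemize}
\item Before time $-m_K$ both orbits are near the orbit of $q$, where $a_\omega=0$. This gives a factor of at most $e^{-|\chi_q|n'/3}$.
\item The interval $[-m_K,0)$ gives a factor of at most $N^{C_K}$.
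\item On $[0,j)$, the induction hypothesis, (R3), and~\eqref{e:good} give a factor of at most $\exp(j(\chi_0+\Lambda'(\sigma)+C\delta^3)+n^{2/3}+C_K)$. This is at most $e^{2n^{2/3}}$, because $\chi_0+\Lambda'(\sigma)\le-\beta/4$.
\end{itemize}
Since $n'\ge n_0^{3/4}$, the first factor dominates, and~\eqref{e:sync} is proved.

By~\eqref{e:newlambda}, \eqref{e:good}, and~\eqref{e:sync}, the average of $\lambda_{g_\omega}$ along $y'$ over each block of length $n+n'$ is $C\delta^3$-close to $\chi_0+\Lambda'(\sigma)$. Let $\Gamma$ be the closure of the union of all such orbits $y'$. Every invariant measure on $\Gamma$ has its exponent in this range.

Different concatenations give orbits that are separated at a scale depending only on $K$. So the entropy of $\Gamma$ is at least
\[
 \frac{\log(\pi J^{n/T}/4)}{n+n'}\ge h(K)-\tfrac12\sigma^2\beta-C\delta^3 .
\]
The variational principle provides $\nu$. \qed

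\section{Proof of Theorem~\ref{t1}}\label{s:proof}

For $g\in\BM$ let $h_*(g)=\min_tP_g(t)$. Every invariant measure with $\chi=0$, ergodic or not, has entropy at most $h_*(g)$. Let $\mathcal O'$ be the $C^1$-interior of the set of $g\in\BM$ for which there is $c>0$ such that
\begin{equation}\label{e:gap}
 h(\nu)\le h_*(g)-c\quad\text{for every ergodic $\nu$ with }|\chi(\nu)|\le c .
\end{equation}

\begin{proposition}\label{p:gap}
The set $\mathcal O'$ is dense in $\BM$.
\end{proposition}

\begin{proof}
It suffices to approximate a $C^\infty$ map $f\in\BM$. Write $h_*=h_*(f)$ and
\[
 F(\sigma)=P_f(-\sigma)=\sup_\mu\big(h(\mu)+\sigma\chi(\mu)\big).
\]
Passing to $f^{-1}$ replaces $F(\sigma)$ by $F(-\sigma)$. We may thus assume that either $0$ is a minimum point of $F$, in which case we put $\sigma=0$, or all minimum points are positive, in which case $\sigma$ denotes the smallest one.

\smallskip
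\emph{Choice of two measures.} We choose ergodic measures $\mu_\pm$, with exponents $\chi_-\le0\le\chi_+$, such that $\mu_+$ is an equilibrium state of $\sigma\lambda$. With $\Delta=h_*-h(\mu_-)-\sigma\chi_-$, one of the following will hold:
\begin{enumerate}
\item[(i)] $\sigma=0$ and $\Delta=0$;
\item[(ii)] $\sigma>0$, $\chi_-<0$, and $\Delta=0$;
\item[(iii)] $\sigma>0$, $\chi_-<0=\chi_+$, and $\Delta\le\tau|\chi_-|$, where $\tau=\sigma/(4\sigma+2)$.
\end{enumerate}
Since $\sigma$ is a minimum point, (F1) gives ergodic equilibrium states of $\sigma\lambda$ with $\chi\ge0$ and with $\chi\le0$. This yields (i) or (ii), unless $\sigma>0$ and none of them has negative exponent. In that case one of them has exponent zero, and we take it as $\mu_+$. We take as $\mu_-$ an ergodic equilibrium state of $(\sigma-\tau)\lambda$. Its exponent is negative, because $\sigma$ is the smallest minimum point. Moreover $\Delta=h_*-F(\sigma-\tau)-\tau\chi_-\le\tau|\chi_-|$. In all cases $\mu_\pm$ have positive entropy, by~\eqref{e:notfrozen}.

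\smallskip
\emph{Choice of the perturbation.} Let $\delta$ be small. By (F2) there are horseshoes $K_\pm$, with entropy at least $h(\mu_\pm)-\delta^3$, whose exponents have the sign $\pm$ and are $\delta^3$-close to $\chi_\pm$. They are disjoint, since the signs differ.

Apply Proposition~\ref{p:lower} to $(f,K_-,\sigma)$. Using~\eqref{e:reverse}, apply it also to $(f^{-1},K_+,-\sigma)$. Its hypothesis holds in the first case because $\sigma=0$ or $\chi_-<0$, and in the second because $\Lambda'(-\sigma)\le-\beta/2$. For large $N$ the two events depend on disjoint sets of coordinates. So both occur with probability at least $e^{-2n_0}$.

In cases (ii) and (iii), apply Proposition~\ref{p:upper} to $f$ with $\psi=\sigma\lambda$ and parameter $\sigma$. In case (i), apply it to both $f$ and $f^{-1}$, with $\psi=0$ and parameter $1/2$. The hypothesis on $\psi$ is~\eqref{e:notfrozen}. As $e^{-2n_0}>2e^{-3n_0}$, some $\omega$ satisfies all these conclusions. Let $g$ be any map in a small $C^1$-neighborhood of $g_\omega$.

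\smallskip
\emph{Measures with small exponent.} Let $\nu$ be ergodic for $g$, with $|\chi(\nu)|\le\delta^3$. In cases (ii) and (iii) we have $\int\sigma(\lambda+a_\omega)\,d\nu=O(\delta^3)$ by~\eqref{e:newlambda}. Hence
\begin{equation}\label{e:up1}
 h(\nu)\le h_*+\Lambda(\sigma)+C\delta^3 .
\end{equation}
In case (i), by~\eqref{e:reverse}, we get $h(\nu)\pm\frac12\int a_\omega\,d\nu\le h_*+\Lambda(1/2)+C\delta^3$ with both signs. Hence
\begin{equation}\label{e:up2}
 h(\nu)\le h_*-\beta/8+C\delta^3 .
\end{equation}

\smallskip
\emph{The minimum of the pressure.} The two measures given by Proposition~\ref{p:lower} are hyperbolic and have positive entropy. By (F2) they are approximated by horseshoes, which persist. So $g$ has invariant measures $\nu_\pm$ with
\[
 \chi(\nu_\pm)=\chi_\pm+(\sigma\pm\tfrac12)\beta+O(\delta^3),\qquad h(\nu_\pm)\ge h(\mu_\pm)-\tfrac12\sigma^2\beta-C\delta^3 .
\]
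In particular $\chi(\nu_-)<0<\chi(\nu_+)$, and
\begin{align*}
 h(\nu_-)+\sigma\chi(\nu_-)&\ge h_*+\Lambda(\sigma)-\Delta-C\delta^3,\\
 h(\nu_+)+\sigma\chi(\nu_+)&\ge h_*+\Lambda(\sigma)+\sigma\beta-C\delta^3 .
\end{align*}
Choose $p\in(0,1)$ such that $p\nu_++(1-p)\nu_-$ has exponent zero. Its entropy is at most $h_*(g)$, so
\begin{equation}\label{e:low}
 h_*(g)\ge h_*+\Lambda(\sigma)+p\sigma\beta-(1-p)\Delta-C\delta^3 .
\end{equation}

We compare the estimates. In case (i), inequalities~\eqref{e:up2} and~\eqref{e:low} give $h_*(g)-h(\nu)\ge\beta/8-C\delta^3$. In cases (ii) and (iii), the weight $p$ is bounded below independently of $\delta$, because $\chi_-<0$. In case (ii) we have $\Delta=0$. In case (iii), the relation $(1-p)|\chi(\nu_-)|=p\chi(\nu_+)$ gives
\[
 (1-p)\Delta\le(1+O(\delta))\,\tau p\,(\sigma+\tfrac12)\beta\le\tfrac12p\sigma\beta .
\]
So in both cases~\eqref{e:up1} and~\eqref{e:low} give $h_*(g)-h(\nu)\ge p\sigma\beta/2-C\delta^3$.

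Since $\beta=2\delta^2/5$, in all cases~\eqref{e:gap} holds with $c=\delta^3$ once $\delta$ is small. Thus $g_\omega\in\mathcal O'$, and $g_\omega$ is $C\delta$-close to $f$.
\end{proof}

Let $\mathcal O$ be the union of $\mathcal O'\cap\mathcal R$ and the set of Anosov maps in $\mathcal R$. It is open. To see that it is dense, consider an open subset of $\mathcal R$ that contains no Anosov map. Each of its elements has an ergodic measure with $\chi\ge0$ and one with $\chi\le0$, since otherwise $E^c$ would be uniformly hyperbolic. Two applications of Ma\~n\'e's ergodic closing lemma~\cite{Ma82} and Franks' lemma give a smaller open set whose elements have saddles of both indices.

Blender-horseshoes of both types then exist on an open and dense subset, see~\cite{BD} and~\cite[Section 2.4]{DGZ}. By~\cite{CPot}, every map in an open and dense subset of $\PH$ either has a proper quasi-attractor or has both strong foliations minimal. The first alternative is excluded by transitivity. So our open set meets $\BM$, and by Proposition~\ref{p:gap} it meets $\mathcal O'$.

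Now let $f\in\mathcal O'$ be $C^{1+\alpha}$. No ergodic equilibrium state of any $t\varphi$ has exponent zero. Indeed, its entropy would be $P_f(t)\ge h_*(f)$, contrary to~\eqref{e:gap}. By (F1), the function $P_f$ is therefore not constant on any interval. So it has a unique minimum point $t_*$, and item (4) is~\eqref{e:gap}.

Theorem~\ref{t2} gives item (2) and the analyticity in item (1). At $t_*$, by (F1), there are ergodic equilibrium states with $\chi\ge0$ and with $\chi\le0$. Both exponents are nonzero, so $P_f$ is not differentiable at $t_*$. Lemma~\ref{l:phases} gives item (3). \qed

\medskip
We end with the consequence for the entropy spectrum. Let $\mathcal L(\xi)$ be the set of points with central Lyapunov exponent $\xi$.

\begin{corollary}\label{c:spectrum}
For every $f\in\mathcal O'$, the function $\xi\mapsto h_{\rm top}(f,\mathcal L(\xi))$ lies strictly below its concave envelope at $\xi=0$.
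\end{corollary}

\begin{proof}
By~\cite[Main Theorem and Section 2.2]{DGZ}, this function is continuous, and for $\xi\ne0$ it is the supremum of the entropies of the ergodic measures with exponent $\xi$. By~\eqref{e:gap}, its value at $0$ is less than $h_*(f)$. As above, at the minimum point of $P_f$ there are two ergodic equilibrium states with exponents of opposite signs. Their convex combination with exponent zero has entropy $h_*(f)$.
\end{proof}

\end{document}
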